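\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\pv}{\mathbf{p}}
\newcommand{\qv}{\mathbf{q}}
\newcommand{\kv}{\mathbf{k}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\n}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\vep}{\varepsilon}
\newcommand{\inc}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

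\title{Infrared exponent and gauge choice:\\ asymptotics of quantum Dirac field in lattice electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider four-dimensional noncompact lattice quantum electrodynamics, with a massless photon and a dynamical Wilson--Dirac field of any positive bare mass. For sufficiently small charge we determine, non-perturbatively, the leading long-distance behavior of the electron propagator. It has the free form $|x|^{-3/2}e^{-M(x)}$, multiplied by a power $|x|^\kappa$. In covariant gauges $\kappa$ is given exactly by Abrikosov's formula, with the renormalized charge, and is proportional to the limit of the correlation of the radial component $x\cdot A$ of the potential. Hence there is a gauge in which the propagator has free asymptotics in all directions at once. We also find the direction-dependent exponent of Dirac's gauge-invariant electron field.
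\end{abstract}

\section{Introduction}

Can a charged field approach a free one at large times? The traditional answer is negative, and it is followed by a modification of the asymptotic dynamics. Herdegen \cite{her21} has shown that for the classical Dirac field in a long-range external field the answer depends on the gauge. Unmodified wave operators exist, and are complete, in suitable gauges in which $x\cdot A(x)$ vanishes at timelike infinity. He asked whether such a formulation is possible in quantum field theory.\footnote{His later work constructs a gauge of this type for the free quantum potential \cite{her22} and treats the Dirac field in the lowest order of perturbation theory; see the review \cite{her24}.}

The first quantity on which this can be tested is the electron propagator. For a free field it decays in Euclidean space as $|x|^{-3/2}e^{-m|x|}$, which is the counterpart of a pole on the mass shell. A summation of soft photon diagrams, due to Abrikosov \cite{abr56}, predicts in the covariant gauge with parameter $\xi$ an additional factor $|x|^{(3-\xi)\alpha/2\pi}$. This factor is absent in the Fried--Yennie gauge $\xi=3$ \cite{fy58}.\footnote{See also \cite{kib68}, and \cite{js68} for noncovariant gauges. A recent calculation for dressed fields, in which the function $1-\vartheta\cot\vartheta$ of our Theorem \ref{main}(D) appears, is \cite{sw26}.} To our knowledge the prediction has not been proved in any four-dimensional gauge theory with dynamical charges.\footnote{Gauss' law excludes a sharp mass of charged states \cite{buc86}, but does not determine the singularity. Infraparticle states have been constructed for a nonrelativistic electron, without pair creation \cite{cfp}. The infrared behavior of the photon sector of cutoff electrodynamics was studied in \cite{dh92}, and charged sectors on the lattice in \cite{fm87}. For a survey see \cite{dd23}.}

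Here we prove it for lattice quantum electrodynamics in infinite volume, with the full fermion determinant and with the photon mass removed. The bare electron mass is any positive number in lattice units, and the charge is small depending on that mass. The exponent turns out to be
\[
 \kappa=e^2\lim_{|x|\to\infty}x^ax^b\la A_a(x)A_b(0)\ra .
\]
Thus the classical criterion has an exact quantum counterpart: the propagator has free asymptotics if and only if this correlation of $x\cdot A$ vanishes at infinity. We stress that the result is Euclidean and that the lattice spacing is fixed. Real time wave operators are not constructed.

There are three difficulties. Vacuum polarization makes the massless electromagnetic field non-Gaussian. The self-interaction of the electron trajectory decays as the inverse square of time, just too slowly for the usual renewal methods. Finally, because of spin, trajectories do not have positive weights. For the first we use the Langevin representation of convex gradient fields.\footnote{This method comes from \cite{ns97,fs97}, and its combination with weighted singular integral bounds from \cite{cs14}.} For the other two we subtract from the interaction an explicit term, which produces the exponent, and control the rest by an expansion which needs no positivity.\footnote{Cone points and the renewal scheme are taken from the Ornstein--Zernike theory \cite{civ03}. The expansion is a relative of the lace expansion \cite{bs85}, and the matching of moments in Appendix \ref{ren} follows an idea of \cite{hhs03}.}

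Section \ref{model} defines the model and states the result. In Section \ref{ext} the propagator in an external field is written as a sum over trajectories of bounded speed. Section \ref{elm} lists the properties of the interacting electromagnetic field, and Section \ref{self} applies them to a trajectory. The sum over trajectories is evaluated in Section \ref{asy} in one convenient gauge, and other gauges are treated in Section \ref{gau}. Section \ref{disc} contains comments. The estimates of the electromagnetic field and a renewal lemma are proved in the Appendices.

\section{The model and its gauges}\label{model}

Points of $\Z^4$ are written $x=(x^0,\x)$, and $\mathsf e_a$, $a=0,\dots,3$, are the unit vectors. A potential assigns a real number $A_\beta=A_a(x)$ to each bond $\beta=(x,x+\mathsf e_a)$. For a current $j$ we put $A(j)=\sum_\beta A_\beta j_\beta$. Let $\gamma_a$ be hermitian Dirac matrices and $P_a^\pm=\frac12(1\pm\gamma_a)$. The Wilson--Dirac operator on $\ell^2(\Z^4,\mathbb C^4)$, with mass $m>0$ and charge $e>0$, is
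\[
 D_A=m+4-\sum_a\big(P_a^-U_a+P_a^+U_a^*\big),\qquad (U_a\psi)(x)=e^{-ieA_a(x)}\psi(x+\mathsf e_a).
\]
Each of the four summands is unitary, so $G=D_A^{-1}$ is given by a Neumann series. Its kernel $G(x,y)$ is a combination of phases $e^{ieA(j)}$, where $j$ is the unit current along a path from $y$ to $x$.

Let $H_\Lambda$ be the restriction of $1-D_A/(m+4)$ to a finite rectangular box $\Lambda$. Up to a constant, the fermion determinant in $\Lambda$ is $e^{-\Gamma}$, where
\begin{equation}\label{Gamma}
 \Gamma(A)=\sum_{x\in\Lambda}\sum_{L\geq1}L^{-1}\tr H_\Lambda^L(x,x).
\end{equation}
This function is gauge invariant, and it is real because $\gamma_5D_A\gamma_5=D_A^*$. Besides the covariance under lattice symmetries we shall use the identities
\begin{equation}\label{sym}
 JD_AJ^{-1}=D_{-A},\qquad \mathcal ID_A^*\mathcal I=D_{A'}.
\end{equation}
Here $J$ is an antiunitary map of $\mathbb C^4$ which commutes with all $\gamma_a$ and satisfies $J^2=-1$. The operator $\mathcal I$ is the inversion $(\mathcal I\psi)(z)=\psi(x-z)$, for any fixed $x$, and $A'$ is the pull-back of the one-form $A$ by this inversion.

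Let $P_L$ be the projection onto gradients, $P_T=1-P_L$, and $\Cc=(-\Delta+\sigma^2)^{-1}$ with $0<\sigma\leq1$. For $\xi\geq0$ we multiply the centered Gaussian measure with covariance $\Cc(P_T+\xi P_L)$ by $e^{-\Gamma}$ and normalize it. We let $\Lambda\uparrow\Z^4$ and then $\sigma\downarrow0$; the existence of the limits is part of Theorem \ref{photon}. The resulting expectation is denoted by $\la\cdot\ra_\xi$, and the two propagators are
\[
 \Dc^\xi_{ab}(x)=\la A_a(x)A_b(0)\ra_\xi,\qquad
 S_\xi(x)=\la\psi(x)\bar\psi(0)\ra_\xi=\la G(x,0)\ra_\xi .
\]
The law of $P_TA$ does not depend on $\xi$, and $P_LA$ is a Gaussian field independent of $P_TA$.

We also consider Dirac's gauge-invariant field \cite{dir55}, that is, the field in the Coulomb gauge. Let $h_x$ be the current supported in the slice $y^0=x^0$ and equal there to the spatial gradient of $(-\Delta_{\Z^3})^{-1}(\y-\x)$. Then
\[
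 S_C(x)=\big\la G(x,0)\,e^{ieA(h_0-h_x)}\big\ra_\xi ,
\]
which does not depend on $\xi$. The variable $A(h_0-h_x)$ is the $L^2$-limit obtained by cutting off $h_0$ and $h_x$ at the same distance from their centers.

\begin{thm}\label{main}
Let $m>0$ and $v_0\geq2$. There is $e_0>0$ such that for $0<e\leq e_0$ the following holds as $|x|\to\infty$.
\begin{itemize}
\item[(A)] There is a number $Z_3=1+O(e^2)$ such that
\begin{equation}\label{Das}
 \Dc^\xi_{ab}(x)=\frac{1}{8\pi^2|x|^2}\Big[(Z_3+\xi)\delta_{ab}+2(Z_3-\xi)\frac{x^ax^b}{|x|^2}\Big]+O(|x|^{-17/8}).
\end{equation}
We put $\alpha=Z_3e^2/4\pi$.
\item[(B)] There are a norm $M$ on $\R^4$, independent of $\xi$, and a continuous function $\Rc_\xi$ on the unit sphere, with values in matrices of rank two, such that uniformly in all directions
\begin{equation}\label{Sas}
 S_\xi(x)=|x|^{-\frac32+\kappa}\,e^{-M(x)}\big[\Rc_\xi(x/|x|)+o(1)\big],\qquad
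 \kappa=\frac{\alpha}{2\pi}\Big(3-\frac{\xi}{Z_3}\Big).
\end{equation}
\item[(C)] One has $\kappa=e^2\lim x^ax^b\Dc^\xi_{ab}(x)$. The asymptotics has the free form, $\kappa=0$, exactly for $\xi=3Z_3$.
\item[(D)] In the cone $\mathsf C=\{x:\max_i|x^i|\leq v_0x^0\}$ the function $S_C$ has the form \eqref{Sas}, with the same $M$, with a continuous amplitude of rank two, and with
\[
 \kappa=\frac{2\alpha}{\pi}(1-\vartheta\cot\vartheta),\qquad \tan\vartheta=|\x|/x^0 .
\]
\end{itemize}
\end{thm}

Throughout, $v=(1,\vv)\in\mathsf C$ is a fixed direction, and all estimates are uniform in $v$. Constants $c,C$ depend only on $m$ and $v_0$. Constants $C_*$ may also depend on two large parameters $V$ and $K$ introduced below. The charge is chosen last.

\section{Dirac propagator in external field}\label{ext}

For $p\in\R^4$, and for every potential,
\begin{equation}\label{accr}
 \Rp\big(e^{p\cdot x}D_Ae^{-p\cdot x}\big)=m+4-\sum_ae^{p_a\gamma_a}\Rp U_a
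 \geq\mu(p)+\sum_ae^{-|p_a|}(1-\Rp U_a),
\end{equation}
where
\[
 \mu(p)=m+4-\sum_a\cosh p_a-\Big(\sum_a\sinh^2p_a\Big)^{1/2}.
\]
The function $\mu$ is strictly concave. Let $p^*$ maximize $p\cdot v$ on $\{\mu\geq0\}$. Since $-\partial_a\mu$ has the sign of $p_a$, we have $p_0^*\geq c$, and so $\mu(0,\pv^*)\geq c$. For any quantity $F$ associated with a displacement $y\in\Z^4$ we write $F^p=e^{p\cdot y}F$.

Let $1_t$ be the projection onto the slice $x^0=t$, and let $\iota_t$ embed $\ell^2(\Z^3,\Ran P_0^+)$ into that slice. The operators $g_t=\iota_t^*G\iota_t$ have strictly positive real parts. With principal square roots we define
\[
 T_t=g_t^{-1/2}\iota_t^*G\iota_{t-1}g_{t-1}^{-1/2},\qquad
 T^\inc_1=g_1^{-1/2}\iota_1^*G1_0,\qquad
 T^\out_n=1_nG\iota_{n-1}g_{n-1}^{-1/2}.
\]

\begin{lem}\label{markov}
(i) For $n\geq2$ one has $1_nG1_0=T_n^\out T_{n-1}\cdots T_2T_1^\inc$.

(ii) For $A=0$ the kernel $\pi^0(\y)=e^{p^*\cdot(1,\y)}T_1(\y,0)$ is a real scalar, and
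\begin{equation}\label{pi0}
 \sum_\y\pi^0(\y)=1,\quad \sum_\y(\y-\vv)\pi^0(\y)=0,\quad
 \Big|\sum_\y e^{i\qv\cdot\y}\pi^0(\y)\Big|\leq e^{-c|\qv|^2}\ \text{ on }[-\pi,\pi]^3.
\end{equation}
\end{lem}
\begin{proof}
(i) Let $f$ be supported in $x^0<t$, and let $\psi_+$ be the restriction of $\psi=G(f-\iota_tg_t^{-1}\iota_t^*Gf)$ to $x^0\geq t$. Then $\iota_t^*\psi_+=0$. A step from $t-1$ to $t$ carries the factor $P_0^+$, so the restriction of $D_A\psi_+$ to $x^0\geq t$ lies in $\Ran\iota_t$. Hence $(\psi_+,D_A\psi_+)=0$, and $\psi_+=0$ by \eqref{accr}. Thus $Gf=G\iota_tg_t^{-1}\iota_t^*Gf$ for $x^0\geq t$. Iteration gives (i).

(ii) For $A=0$, with $b=m+4-\sum_{i=1}^3\cosh p_i$,
\[
 \sum_xe^{p\cdot x}P_0^+G(x,0)P_0^+=\frac{b-e^{-p_0}}{b^2+1-\sum_i\sinh^2p_i-2b\cosh p_0}\,P_0^+ .
\]
So $g$ and $T$ are real scalar convolutions, and $\iota_t^*G\iota_0=gT^t$ for $t\geq0$. For real $\pv$ near $\pv^*$ the position of the pole shows that $\sum_\y e^{\pv\cdot\y}T(\y)=e^{-E(\pv)}$, where $E>0$ and $\mu(E,\pv)=0$. The first two relations now follow from the definition of $p^*$. By \eqref{accr}, for $\qv\neq0$ the symbol of $D_0$ at $(s+iq_0,\pv^*+i\qv)$ is invertible for $0\leq s\leq p_0^*+c|\qv|^2$. A shift of the $q_0$-contour gives the third relation.
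\end{proof}

To control the dependence on $A$, for a function of finitely many variables $eA_\beta$ we put
\[
 |f|_\eta=\sum_{k\geq0}\frac{\eta^k}{k!}\sum_{\beta_1,\dots,\beta_k}\sup_A|\partial_{\beta_1}\cdots\partial_{\beta_k}f|,
 \qquad\partial_\beta=\frac{\partial}{\partial(eA_\beta)} .
\]
This norm is submultiplicative. A \emph{graded kernel} is a series $F(\zeta)=\sum_L\zeta^LF^{(L)}$ in which $F^{(L)}(x,y)$ is a combination of the phases of paths from $y$ to $x$ with at most $L$ steps. Graded kernels form a Banach algebra with the norm $|F|_\eta=\sum_Le^{\eta L}\sup_y\sum_x|F^{(L)}(x,y)|_\eta$.

\begin{lem}\label{local}
There is $\eta_0>0$ such that $T^{p^*}$, $T^{\inc,p^*}$ and $T^{\out,p^*}$ are the values at $\zeta=1$ of translation covariant graded kernels with $|\cdot|_{\eta_0}\leq C$. Moreover, $|\tr H_\Lambda^L(x,x)|_{\eta_0}\leq Ce^{-\eta_0L}$.
\end{lem}
\begin{proof}
Suppose that $|F|_{\eta_1}\leq C$, and that the operator norm of $F(\zeta)$ is at most $q<1$ for all $A$ and all $|\zeta|\leq\zeta_0$, where $\zeta_0>1$. Cauchy's estimate gives $|F^k|_0\leq q^k\sum_L(2L+1)^4\zeta_0^{-L}\leq\frac14$ for some $k$. By convexity in $\eta$,
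\[
 |F^k|_\eta\leq|F^k|_0+(\eta/\eta_1)|F^k|_{\eta_1}\leq\tfrac12
\]
for small $\eta$. Then every power series in $F$ with bounded coefficients converges in $|\cdot|_\eta$.

The choice $F=\zeta H_\Lambda$ gives the last claim. Next let $Q=1-\tau e^{\pv^*\cdot\x}D_Ae^{-\pv^*\cdot\x}$. By \eqref{accr}, $\|Q\|\leq1-c$ for a small $\tau>0$. The observation applies to $\zeta Q$ and controls $G(\zeta)=\tau(1-\zeta Q)^{-1}$. On a disc of radius greater than one $G(\zeta)$ is bounded and $\Rp G(\zeta)\geq\tau/2$. Hence the observation also applies to $F=1-\tau'\iota_t^*G(\zeta)\iota_t$ with a small $\tau'>0$, and the binomial series controls $g_t^{-1/2}$. The same series converge with $\pv^*$ replaced by $0$, and their kernels differ only by the factor $e^{\pv^*\cdot(\x-\y)}$. Taking products we obtain the lemma.
\end{proof}

We shall describe trajectories by \emph{letters} of three kinds: first, inner and last. A letter $\mathfrak a$ has a duration $k\geq1$, a displacement $(k,\y)$ with $|\y|_1\leq Vk$, a size $L\geq k+|\y|_1$, a matrix weight $w$ and a scalar function $W(A)$. A \emph{word} is a finite sequence of letters. It determines a polygon starting at $0$, with one straight segment per letter.

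The part of the polygon between $t-1$ and $t$ is called step $t$, or simply time $t$. We represent it by the lattice current
\[
 j_{t,a}(x)=\int_{\text{step }t}1_{[0,1]}(z^a-x^a)\prod_{b\neq a}(1-|z^b-x^b|)_+\,dz^a .
\]
If $A$ is a gradient, $A(j_t)$ is the increment along the step of the multilinear interpolation of the gauge function. Let $W_t$ be the translated function $W$ of the letter which begins with step $t$, and $W_t=0$ if there is no such letter. We put
\[
 \Vc_t=ieA(j_t)+W_t(A).
\]

\begin{pr}\label{words}
Let $\eta=\eta_0/8$. For all large $V$ the letters can be chosen so that, for $|p-p^*|\leq\eta$:
\begin{itemize}
\item[(A)] $\sum_{\mathfrak a}e^{\eta L}|w^p|\leq C$, and there are at most $CL^4$ letters of size $L$.
\item[(B)] $W$ is gauge invariant and depends on the bonds within distance $CL$ of the initial point of the letter. Also $W(0)=0$ and $|W|_\eta\leq e^{-\eta L}$.
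\item[(C)] The sum of $w^p$ over inner letters with displacement $(k,\y)$ is $\delta_{k1}T^p(\y)|_{A=0}$, up to an error whose $\ell^1$-norm with weight $e^{\eta(k+|\y|_1)}$ is at most $Ce^{-cV}$. The same holds for first and last letters, with $T^\inc$ and $T^\out$.
\item[(D)] For $x=(n,\x)\in\mathsf C$, $n\geq2$, uniformly in $A$,
\begin{equation}\label{Gwords}
 G(x,0)=\sum w(\mathfrak a_N)\cdots w(\mathfrak a_1)\exp\sum_{t=1}^n\Vc_t+O(e^{-p^*\cdot x-n}).
\end{equation}
The sum is over words from $0$ to $x$ with $N\geq2$, in which $\mathfrak a_1$ is first, $\mathfrak a_N$ is last, and the other letters are inner.
\end{itemize}
\end{pr}
\begin{proof}
Write the product in Lemma \ref{markov} as a sum over positions $\x_0=0,\x_1,\dots,\x_n=\x$. Call $t$, $0<t<n$, a cone time if $|\x_s-\x_t|_1\leq V|s-t|$ for all $s$. Cone times cut the sequence into blocks. By the triangle inequality the conditions on different blocks are independent: each block satisfies the cone condition at those of its ends which are cuts, and it has no interior cone time of its own.

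Let $L$ be the total degree in $\zeta$ of a block of duration $k\geq2$. Each interior time is an end of an interval on which the mean speed exceeds $V$. These intervals cover a length at least $k/4$, and they have a subcover of multiplicity at most two. Hence $L\geq Vk/8$.

Let $\mathcal T$ be the sum of the kernels of all blocks of given kind, displacement and degree. By Lemma \ref{local},
\[
 \sum_{k\geq2}\sum_{\y,L}e^{4\eta L}|\mathcal T^{p^*}|_{\eta_0}\leq\sum_{k\geq2}C^ke^{-\eta Vk/2}\leq Ce^{-cV}.
\]
The corresponding sum for $k=1$ is bounded, and the jumps with $|\y|_1>V$ missing from it contribute $O(e^{-cV})$. Sequences with no cone time give the remainder in \eqref{Gwords}.

Let $j$ be the current of the segment which joins the ends of the block. The function $O=\mathcal Te^{-ieA(j)}$ is gauge invariant, and $|O|_\eta\leq e^{\eta L}|\mathcal T|_\eta$ since $\|j\|_1\leq L$. Put $\varrho=4e^{\eta L}|O|_\eta$. For each matrix entry $r$ of $O(A)-O(0)$ we write
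\[
 r=\varrho e^W-\varrho,\qquad W=\log(1+r/\varrho),\qquad |W|_\eta\leq e^{-\eta L}.
\]
Thus $O$ is a sum of a bounded number of terms $we^W$, whose weights add up to $O(0)$. These terms are the letters, and (A)--(D) follow.
\end{proof}

\section{Electromagnetic field in the polarized vacuum}\label{elm}

To average \eqref{Gwords} we need the following theorem. Its three parts are proved in Appendices \ref{resp}, \ref{phot} and \ref{cum}, respectively. For a finite set $S\subset\Z$ we write $\ell(S)=1+\max S-\min S$.

\begin{thm}\label{photon}
Let $V$ and $K\geq1$ be given, and let $e$ be small enough.

(i) The limits defining $\la\cdot\ra_\xi$ exist. The limit measure is even and invariant under translations and lattice symmetries, and the variables $A_\beta$ have Gaussian tails.

(ii) Formula \eqref{Das} holds. For $\xi=Z_3$ the Fourier transform of $\Dc^\xi$ is $Z_3|k|^{-2}+O(|k|^{-3/2})$.

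(iii) For each word of duration $n$,
\begin{equation}\label{cumexp}
 \Big\la\exp\sum_t\Vc_t\Big\ra_\xi=\exp\Big[-\frac{e^2}2\sum_{s,t}(j_s,\Dc^\xi j_t)+\sum_{\nu\neq0}c_\nu\Big],
\end{equation}
where $\nu=(\nu_t)$ are multi-indices. The number $c_\nu$ depends only on the $\Vc_t$ with $t\in\supp\nu$, and is translation invariant. If $\bar c_\nu$ is the supremum of $|c_\nu|$ over all words, then for every $t$
\begin{equation}\label{cumb}
 \sum_{\nu:\,\nu_t\geq1}K^{|\nu|}\,\ell(\supp\nu)^{3/2}\,\bar c_\nu\leq C_*e .
\end{equation}
This remains true if one adds $\Vc_0=ieA(j_0)$ and $\Vc_{n+1}=ieA(j_{n+1})$, where $j_0$ and $j_{n+1}$ are $h_0$ and $-h_x$ with a cutoff. The bound is uniform in the cutoff, and each $c_\nu$ converges when the cutoff is removed.
\end{thm}

\section{Self-interaction of the trajectory}\label{self}

In this and the next section we take $\xi=Z_3$ and omit this index. Then
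\begin{equation}\label{Dfe}
 e^2\Dc_{ab}(x)=\frac\alpha\pi\,\frac{\delta_{ab}}{|x|^2}+O(e^2|x|^{-17/8}).
\end{equation}
Let $x_t$ be the point of the polygon at time $t$. We put $y_t=x_t-x_{t-1}$, so that $\sum_xj_{t,a}(x)=y_t^a$, and $u_t=x_t-tv$. The vectors $u_t$ are purely spatial. For a set $S$ let $u(S)=u_{\max S}-u_{\min S-1}$. We denote
\[
 \lambda=\frac{\alpha}{\pi|v|^2},\qquad f_0=0,\quad f_l=l^{-2}\ \ (l\geq1),\qquad b_l=f_l-2f_{l+1}+f_{l+2}=O((1+l)^{-4}).
\]
The explicit term which we separate from the interaction is
\[
 \Psi=-\lambda\sum_{1\leq s\leq t\leq n}\Big(f_{t-s}\,y_s\cdot y_t-\tfrac12b_{t-s}|u_t-u_{s-1}|^2\Big).
\]
The exponent in \eqref{cumexp} equals $\Psi+\sum_{S\subset[1,n]}\Phi_S$. Here $\Phi_S$ is the sum of the $c_\nu$ with $\supp\nu=S$, to which, if $S=\{s,t\}$ with $s\leq t$, we add
\[
 \varphi_{st}=-(1-\tfrac12\delta_{st})e^2(j_s,\Dc j_t)+\lambda f_{t-s}\,y_s\cdot y_t-\tfrac12\lambda b_{t-s}|u(S)|^2 .
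\]
Since the speed is bounded, \eqref{Dfe} gives
\begin{equation}\label{phib}
 |\varphi_{st}|\leq C_*e^2\big(\ell^{-17/8}+\ell^{-3}|u(S)|\big),\qquad |u(S)|\leq C_*\ell,\qquad \ell=\ell(S).
\end{equation}

\begin{lem}\label{Psi}
For words from $0$ to $x=(n,\x)$,
\[
 \Psi=\frac\alpha\pi\log n+q\cdot x+q'+\chi(x)+\sum_{t=1}^n\big[\psi_t(u_t)+\psi_t(u_n-u_{n-t})\big].
\]
Here $q\in\R^4$ and $q'\in\R$ are constants of order $e^2$, $|\chi(x)|\leq C_*(1+|u_n|)/n$, and
\[
 \psi_t(u)=\lambda t^{-2}\,v\cdot u-\tfrac12\lambda|u|^2\sum_{l\geq t}b_l .
\]
\end{lem}
\begin{proof}
Write $y_t=v+\dot u_t$. The part of $\Psi$ which does not contain $\dot u$ is
\[
 -\frac\alpha\pi\sum_{l<n}\frac{n-l}{l^2}=\frac\alpha\pi\Big(\log n-\frac{\pi^2}6n+\mathrm{const}\Big)+O(n^{-1}).
\]
With $F_t=\sum_{l\geq t}l^{-2}$, the linear part is $-\lambda\sum_tv\cdot\dot u_t(\pi^2/3-F_t-F_{n+1-t})$. Here we use $\sum_t\dot u_tF_t=\sum_tt^{-2}u_t+u_nF_{n+1}$ and the reversed identity.

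For the quadratic part extend $\dot u$ by zero outside $[1,n]$. Since $\sum_{k\geq l}(k-l+1)b_k=f_l$,
\[
 \sum_{s<t}f_{t-s}\,\dot u_s\cdot\dot u_t=\frac12\sum_{-\infty<s\leq t<\infty}b_{t-s}\Big|\sum_{i=s}^t\dot u_i\Big|^2 .
\]
The intervals $[s,t]\subset[1,n]$ cancel in $\Psi$. Those which stick out at one end give the quadratic terms of $\psi_t$. Those which stick out at both ends give $O(|u_n|^2/n^2)$, a function of $x$ only.
\end{proof}

We call the sets $S$ \emph{inner edges}. We introduce additional \emph{boundary edges} $S=\{1,t\}$ and $S=\{n+1-t,n\}$, with $\Phi_S=\psi_t(u(S))$. Different edges may consist of the same times. An edge \emph{spans} the times in $[\min S,\max S]$. A \emph{window} of scale $k\geq0$ is the set of all edges with
\[
 2^k\leq\ell(S)<2^{k+1},\qquad 2^ki<\min S\leq2^k(i+1),
\]
for some $i\in\Z$. A given time is spanned by edges from at most three windows of each scale.

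Let $\theta>0$ be a small constant, to be fixed in the next section. By \eqref{cumb} and \eqref{phib} there are numbers $\phi_S$, independent of the word, such that
\begin{equation}\label{edge}
 |e^{\Phi_S}-1|\leq\phi_S\min\Big\{1,\ \ell^{-1/8}\exp\frac{\theta|u(S)|}{60\sqrt\ell}\Big\},\qquad
 \sum_{S\in I}K^{|S|}\phi_S\leq C_*e
\end{equation}
for each window $I$. Indeed, we take $\phi_S=C_*e^2/\ell$ for boundary edges, and
\[
 \phi_S=C\ell^{1/8}\sum_{\supp\nu=S}\bar c_\nu+C_*e^2\ell^{-2}1_{|S|\leq2}
\]
for inner ones. For the inner edges of a window of scale $k$ we have, more precisely,
\begin{equation}\label{edge2}
 \sum_{S\in I,\ \min S=t}K^{|S|}\phi_S\leq C_*e\,2^{-k}.
\end{equation}

The main object of the next section is
\begin{equation}\label{Omega}
 \Omega_l(\x)=\sum w(\mathfrak a_N)\cdots w(\mathfrak a_1)\exp\sum_{S\subset[1,l]}\Phi_S,\qquad\Omega_0=\delta_0 ,
\end{equation}
where the words lead from $0$ to $(l,\x)$, and only inner letters and inner edges are used. Although the weights are matrices, spin drops out of this sum.

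\begin{lem}\label{scalar}
$\Omega_l(\x)$ is a real multiple of the identity on $\Ran P_0^+$.
\end{lem}
\begin{proof}
Summing the letters back into blocks we find
\[
 \Omega_l(\x)=\sum\big\la T_l(\x_l,\x_{l-1})\cdots T_1(\x_1,\x_0)\big\ra\,e^{-\Psi}.
\]
The sum is over the sequences from $0$ to $\x$ which satisfy the cone condition at both ends. This set of sequences, their division into blocks, and the real number $\Psi$ are invariant under the reversal $\x_t\mapsto\x-\x_{l-t}$. By \eqref{sym} and Theorem \ref{photon}(i), reversal changes the expectation into its hermitian conjugate, and the expectation commutes with $J$. Thus $\Omega_l(\x)$ is hermitian and commutes with $J$. Since $J^2=-1$, its eigenvalues have even multiplicity, and $\Ran P_0^+$ is two-dimensional.
\end{proof}

\section{Long-distance asymptotics}\label{asy}

For a function of the displacement $(l,\x)$, $l\geq1$, we write $u=\x-l\vv$ and
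\[
 \|F\|_{l,\theta}=\sum_\x e^{\theta|u|/\sqrt l}|F(\x)|+l^{3/2}\sup_\x e^{\theta|u|/\sqrt l}|F(\x)| .
\]
Taking the supremum in the factor of longer duration gives $\|F*F'\|_{l+l',\theta}\leq C\|F\|_{l,\theta}\|F'\|_{l',\theta}$. We put $\delta=1/16$. The following lemma is proved in Appendix \ref{ren}.

\begin{lem}\label{renewal}
For sufficiently small $\theta>0$ there are $\vep_0>0$ and $C_0$ with the following property. Let real functions $\pi_r$, $r\geq1$, satisfy
\begin{equation}\label{hyp}
 \sum_rr^{1+\delta}\|\pi_r-\delta_{r1}\pi^0\|_{r,\theta}\leq\vep_0,\qquad
 \sum_{r,\x}\pi_r=1,\qquad\sum_{r,\x}u\,\pi_r=0 .
\end{equation}
Define $\omega_0=\delta_0$ and $\omega_l=\sum_{r\leq l}\omega_{l-r}*\pi_r$. Then $\|\omega_l\|_{l,\theta}\leq C_0$, and
\[
 l^{3/2}\omega_l(\x)=c_0\,e^{-\Xi(u)/l}+o(1),
\]
uniformly in $\x$ and $\pi$. Here $c\leq c_0\leq C$, and $\Xi$ is a quadratic form with $c|u|^2\leq\Xi(u)\leq C|u|^2$.
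\end{lem}

We fix $\theta$ so small that, in addition, $2\theta|u|\leq\eta L/4$ for the displacement of every letter.

In \eqref{Omega} we expand
\[
 \exp\sum_S\Phi_S=\sum_{\mathcal E}\prod_{S\in\mathcal E}(e^{\Phi_S}-1),
\]
where $\mathcal E$ runs over sets of edges. Choose some times as \emph{roots} and mark the letters which contain them. Call an edge of $\mathcal E$ \emph{active} if it spans a time of a marked letter. Mark the letters containing the times $t\in S$ of the active edges $S$, and repeat until nothing changes. The marked letters, with their positions in time, and the active edges form a \emph{diagram}.

The maximal intervals of unmarked times are called \emph{gaps}. For a given diagram the letters in the gaps are arbitrary, and the remaining edges of $\mathcal E$ are arbitrary edges contained in single gaps. The active edges depend on a gap only through its total displacement. Therefore summation over the contents of a gap of duration $l$ gives $\Omega_l$.

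For the single root $1$ we obtain in this way
\begin{equation}\label{reneq}
 \Omega_l=\sum_{r=1}^l\Omega_{l-r}*\Pi_r ,
\end{equation}
where $\Pi_r$ is the sum of the diagrams whose last marked letter ends at time $r$. By Lemma \ref{scalar} and induction, $\Pi_r$ is a real scalar. Equation \eqref{reneq} also holds for $\Omega^p$ and $\Pi^p$.

\begin{lem}\label{diag}
Let $|p-p^*|\leq\eta$, and suppose that $\|\Omega_l^p\|_{l,\theta}\leq C_0$ for $1\leq l\leq n$, where $n\geq\frac12$. If $e$ is small, then $\|\Omega^p_l\|_{l,3\theta/2}\leq C$ for $l\leq2n$, and
\begin{equation}\label{Pib}
 \sum_{r\leq2n}r^{1+\delta}\big\|\Pi_r^p-\delta_{r1}T^p|_{A=0}\big\|_{r,5\theta/4}\leq\vep:=Ce^{-cV}+C_*e .
\end{equation}
The constants and the bound on $e$ do not depend on $n$.
\end{lem}
\begin{proof}
\emph{One diagram.} Call a window occupied if it contains an active edge. In each occupied window we use the second bound in \eqref{edge} for one edge, and the first bound for all other edges. A gap of duration $l_i$ is either spanned entirely by an active edge or not at all, and the first case requires $2^{k+1}>l_i$. Now $\sum_{2^{k+1}>l_i}3\cdot2^{-k/2}\leq15/\sqrt{l_i}$, and $\dot u_t$ is constant along each letter. So the product of the exponentials from \eqref{edge} is at most
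\[
 \exp\frac\theta4\Big(\sum_{\rm gaps}\frac{|u|}{\sqrt{l_i}}+\sum_{\rm marked\ letters}|u|\Big).
\]

Suppose that $\|\Omega^p_{l_i}\|_{l_i,\theta'}\leq C'$ for all gaps. Let $l$ be the total duration, and let $\theta''\leq3\theta/2$ satisfy
\begin{equation}\label{weights}
 \theta''/\sqrt l\leq(\theta'-\theta/4)/\sqrt{l_i}\quad\text{for all gaps}.
\end{equation}
A diagram with $N$ marked letters is majorized by a convolution of at most $2N+1$ factors. We take the supremum in the longest one, at the cost $(2N+1)^{3/2}\leq C^N$. Thus the norm $\|\cdot\|_{l,\theta''}$ of the diagram is at most
\begin{equation}\label{one}
 \prod_{\rm marked\ letters}C''L^{3/2}e^{\eta L/4}|w^p|\ \prod_{\rm active\ edges}\phi_S\ \prod_{\rm occupied\ windows}2^{-k/8},
\end{equation}
where $C''$ depends only on $C'$.

\emph{The sum over diagrams.} We explore a diagram from its roots. On meeting a marked letter for the first time we go through its times $s$. To $s$ we attach each window, not met before, which contains an active edge spanning $s$, together with all active edges of that window. To the times of these edges we attach the letters which contain them, unless they have been met before. This codes the diagram injectively by a forest. We bound the sum of \eqref{one} by dropping all constraints between different branches.

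Let $X_d$ be the supremum over $t$ of the total weight of the trees with at most $d$ generations of letters whose initial letter contains $t$. Suppose that $1+X_d\leq K$. By \eqref{edge}, everything attached to one time $s$ then has total weight at most
\begin{equation}\label{branch}
 \prod_I\Big(1+2^{-k/8}\sum_{\mathcal E\subset I}\prod_{S\in\mathcal E}K^{|S|}\phi_S\Big)\leq\exp(C_*e).
\end{equation}
Here $\mathcal E$ must contain an edge spanning $s$, so at most three windows of each scale contribute. A letter has at most $L$ times and at most $L$ positions containing $t$. Hence, for small $e$,
\[
 X_{d+1}\leq\sum_{\mathfrak a}C''L^{5/2}e^{\eta L/4}|w^p|\exp(C_*eL)\leq\sum_{\mathfrak a}C''L^4e^{\eta L/2}|w^p| .
\]
By Proposition \ref{words}(A) we can choose $K$, before $e$, so that the last sum is at most $K-1$. By induction the sum over diagrams is bounded by $K$ per root. The diagrams which contain an edge contribute at most $C_*e$.

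\emph{The first claim.} We take the roots $\lceil il/4\rceil$, $i=1,\dots,4$. All gaps are then shorter than $l/4$, so \eqref{weights} holds with $\theta'=\theta$ and $\theta''=3\theta/2$.

\emph{The second claim.} We take the root $1$, and use the first claim with $\theta'=3\theta/2$ and $\theta''=5\theta/4$. The times of a window attached to $s$ lie within $3\cdot2^k$ of $s$. Following the branch which leads to the last marked letter we find
\[
 r\leq\prod_{\rm letters}L\ \prod_{\rm windows}(1+3\cdot2^k/s).
\]
We insert these factors, raised to the power $1+\delta$, into \eqref{one}. Those of the letters are covered by the choice of $K$. An edge spanning $s$ has $1\leq\min S\leq s$, so by \eqref{edge2} the sum over $\mathcal E$ in \eqref{branch} is at most $C_*e\min\{1,s2^{-k}\}$. Since
\[
 2^{-k/8}\min\{1,s2^{-k}\}(1+3\cdot2^k/s)^{1+\delta}\leq C2^{-k/16},
\]
the bound \eqref{branch} remains valid. So the diagrams with edges contribute at most $C_*e$ to \eqref{Pib}. The diagrams without edges are single letters, and for their sum we use Proposition \ref{words}(C).
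\end{proof}

We now take $V$ large and then $e$ small, so that $\vep$ is small. The next step is the renormalization of the mass shell.

\begin{pr}\label{tune}
There is $p\in\R^4$ with $|p-p^*|\leq C\vep$ such that $\pi_r=\Pi_r^p$ satisfy \eqref{hyp}.
\end{pr}
\begin{proof}
For $n=1,2,4,\dots$ we construct $p_n$, with $|p_n-p^*|\leq C\vep$, such that the truncated sequence $\Pi_r^{p_n}1_{r\leq n}$ satisfies \eqref{hyp}. Given $p_n$, Lemma \ref{renewal} and \eqref{reneq} give $\|\Omega_l^{p_n}\|_{l,\theta}\leq C_0$ for $l\leq n$. So \eqref{Pib} holds at $p_n$. We parametrize nearby $p$ by
\[
 (p-p_n)\cdot(r,\x)=\frac{ar}{2n}+\frac{\mathbf b\cdot u}{\sqrt{2n}},\qquad |a|,|\mathbf b|\leq\frac\theta4 .
\]
For these $p$ the bound \eqref{Pib} holds with $\theta$ in place of $5\theta/4$ and $C\vep$ in place of $\vep$. With sums over $\x$ and $r\leq2n$ we put
\[
 F(a,\mathbf b)=\Big(2n\big(\textstyle\sum\Pi^p_r-1\big),\ \sqrt{2n}\sum u\,\Pi^p_r\Big)\in\R\times\R^3 .
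\]
Only $r>n$ contribute to $F(0)$, so $|F(0)|\leq C\vep n^{-\delta}$. The Jacobian is
\[
 \begin{pmatrix}\sum r\,\Pi_r^p&\sqrt{2n}\sum u\,\Pi_r^p\\[2pt](2n)^{-1/2}\sum ru\,\Pi_r^p&\sum u\otimes u\,\Pi_r^p\end{pmatrix}
 =\begin{pmatrix}1&0\\0&\sum u\otimes u\,\pi^0\end{pmatrix}+O(\vep+|a|+|\mathbf b|).
\]
For three of the entries this follows from \eqref{Pib} and \eqref{pi0}. The upper right entry is the second component of $F$, and it is estimated by integrating the second row. The leading matrix is invertible by \eqref{pi0}. Hence $F$ has a zero with $|a|+|\mathbf b|\leq C\vep n^{-\delta}$, and this zero defines $p_{2n}$. The same argument with $n=\frac12$ and $p_{1/2}=p^*$ starts the induction.

The increments are summable, so $p_n$ stays within $C\vep$ of $p^*$ and converges. The uniform bound on the moment of order $1+\delta$ allows us to pass to the limit in \eqref{hyp}.
\end{proof}

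\begin{thm}\label{feyn}
Statement (B) of Theorem \ref{main} holds for $\xi=Z_3$, that is, with $\kappa=\alpha/\pi$.
\end{thm}
\begin{proof}
Take $p$ from Proposition \ref{tune}. Lemmas \ref{renewal} and \ref{diag} then apply to $\Omega^p_l$ for all $l$. By \eqref{Gwords}, \eqref{cumexp} and Lemma \ref{Psi}, for $x=(n,\x)\in\mathsf C$,
\[
 S(x)=n^{\alpha/\pi}e^{(q-p)\cdot x+q'+\chi(x)}\,\widetilde\Omega_n^p(\x)+O(e^{-p^*\cdot x-n}).
\]
Here $\widetilde\Omega_n$ is defined as in \eqref{Omega}, but with a first and a last letter and with the boundary edges. The remainder is negligible, since $q$ and $p-p^*$ are small.

We expand $\widetilde\Omega^p_n$ into diagrams with the roots $1$ and $n$. The gaps contain only inner letters and inner edges, so \eqref{one} and \eqref{branch} apply. All times occurring in a tree lie within the distance $\prod L\prod(1+3\cdot2^k)$ of its root. These factors, raised to the power $\delta$, can be inserted into \eqref{one} without spoiling \eqref{branch}. Hence the diagrams in which a tree extends further than $n^{1/4}$ have total norm $O(n^{-\delta/4})$.

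Every other diagram consists of a diagram at the initial end, an independent diagram at the final end, and one central gap. The duration and the deviation $u$ of this gap differ from those of $x$ by $O(n^{1/4})$. By Lemma \ref{renewal},
\[
 n^{3/2}\widetilde\Omega_n^p(\x)=c_0\,\mathcal B^\out\mathcal B^\inc e^{-\Xi(u)/n}+o(1).
\]
Here $\mathcal B^\inc$ and $\mathcal B^\out$ are the absolutely convergent sums of all diagrams at the respective ends. Up to $O(\vep)$ they are the sums over $\y$ of the free kernels $T^{\inc,p^*}$ and $T^{\out,p^*}$. These are matrices of size $2\times4$ and $4\times2$. Their blocks in $\Ran P_0^+$ are the symbol of $g^{1/2}$ at $\pv^*$, which is invertible. So the product has rank two.

With $P(v)=p-q$ we have obtained, uniformly in $v$ and $x\in\mathsf C$,
\begin{equation}\label{final}
 S(x)=n^{\frac\alpha\pi-\frac32}e^{-P(v)\cdot x}\big[R(v)e^{-\Xi(\x-n\vv)/n}+o(1)\big],\qquad c\leq|R(v)|\leq C .
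\end{equation}
The choice $v=x/x^0$ gives \eqref{Sas} in $\mathsf C$, with $M(x)=P(x/x^0)\cdot x\geq c|x|$.

It remains to check regularity. Let $v'\to v$, and take $x$ at a bounded distance from $|v-v'|^{-3/2}v'$. The Gaussian factors for both $v$ and $v'$ then tend to one. Comparing the two versions of \eqref{final} at $x$ and at $2x$ gives $(P(v')-P(v))\cdot x\to0$ and $R(v')\to R(v)$. Varying $x$ by unit vectors gives $P(v')\to P(v)$. Next, for arbitrary $v$ and $v'$, comparison along the ray of $v'$ gives $P(v')\cdot v'\geq P(v)\cdot v'$. So on $\mathsf C$ the function $M$ is a supremum of linear functions.

The images of the interior of $\mathsf C$ under lattice symmetries cover $\R^4\setminus\{0\}$. On the overlaps $M$ and $\Rc$ are determined by $S$, so they agree. Thus \eqref{Sas} holds in all directions. The function $M$ is positive, even, homogeneous and locally convex, hence a norm.
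\end{proof}

\section{Covariant gauges and Coulomb gauge}\label{gau}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (A) is contained in Theorem \ref{photon}.

(B) The current $P_Lj$ is the same for all paths from $0$ to $x$. Integration over the independent Gaussian field $P_LA$ gives the Landau--Khalatnikov relation \cite{lk56}
\[
 S_\xi(x)=S_{Z_3}(x)\exp\Big[-e^2(\xi-Z_3)\int_{[-\pi,\pi]^4}\frac{1-\cos k\cdot x}{|\hat k|^4}\,\frac{d^4k}{(2\pi)^4}\Big],\qquad\hat k_a=e^{ik_a}-1 .
\]
The integral is $(8\pi^2)^{-1}\log|x|+\mathrm{const}+o(1)$. With Theorem \ref{feyn} this gives \eqref{Sas}, where $\kappa=e^2(3Z_3-\xi)/8\pi^2$.

(C) By \eqref{Das}, $x^ax^b\Dc^\xi_{ab}(x)\to(3Z_3-\xi)/8\pi^2$.

(D) We evaluate $S_C$ with $\xi=Z_3$. We use \eqref{cumexp} with $\Vc_0$ and $\Vc_{n+1}$, and remove the cutoff. There are three new kinds of terms.

First, there are the $c_\nu$ with $\nu_0+\nu_{n+1}\geq1$. We treat them as boundary edges, replacing $0$ by $1$ and $n+1$ by $n$ in $\supp\nu$. They satisfy \eqref{edge} by \eqref{cumb}. Those with $\nu_{n+1}=0$ do not depend on the final end of the word, and conversely.

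Second, there are the terms $-e^2(h_0,\Dc j_t)$ and $e^2(h_x,\Dc j_t)$. We have $h_0(\y)=\n(4\pi|\y|)^{-1}+O(|\y|^{-3})$. By \eqref{Dfe}, for $|\x|\leq C_*t$ the potential $e^2\Dc h_0$ equals, up to $O(e^2t^{-9/8})$, the spatial vector
\[
 \mathbf a(t,\x)=4\pi\alpha\int\frac{i\kv\,e^{i\kv\cdot\x-|\kv|t}}{2|\kv|^3}\,\frac{d^3k}{(2\pi)^3} .
\]
This function is smooth for $t>0$ and homogeneous of degree $-1$. With $\tan\vartheta=|\vv|$,
\[
 \vv\cdot\mathbf a(v)=\frac\alpha\pi\int_0^\infty e^{-k}\,\partial_k\frac{\sin k|\vv|}{k|\vv|}\,dk=\frac\alpha\pi(\vartheta\cot\vartheta-1).
\]
Therefore
\[
 -e^2(h_0,\Dc j_t)=\frac{\alpha}{\pi t}(1-\vartheta\cot\vartheta)-\frac{\mathbf a(v)\cdot\dot u_t}{t}+O\big(e^2t^{-9/8}+e^2t^{-2}|u_t|\big).
\]
We sum over $t$ and use $\sum_t\dot u_t/t=\sum_tu_t/(t^2+t)+u_n/(n+1)$. The result is $\frac\alpha\pi(1-\vartheta\cot\vartheta)\log n$, a constant, a term of the type $\chi(x)$, and boundary edges $\{1,t\}$ which satisfy \eqref{edge} with $\phi_S=C_*e^2/t$. By inversion symmetry the terms with $h_x$ give the same at the other end.

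Third, by Theorem \ref{photon}(ii),
\[
 -\frac{e^2}2\big(h_0-h_x,\Dc(h_0-h_x)\big)=-e^2\int(1-\cos k\cdot x)\Big[\frac{Z_3}{|\kv|^2|k|^2}+O\Big(\frac1{|\kv|^2|k|^{3/2}}\Big)\Big]\frac{d^4k}{(2\pi)^4}.
\]
The error term is integrable, so its contribution has a limit by the Riemann--Lebesgue lemma. The integral of $|\kv|^{-2}$ over the unit sphere in $\R^4$ is $4\pi^2$. In polar coordinates the main term therefore gives $-\frac\alpha\pi\log|x|$, a continuous function of $x/|x|$, and $o(1)$.

The inner letters and inner edges are unchanged, and so is $P(v)$. The proof of Theorem \ref{feyn} now applies with the enlarged set of boundary edges. The total exponent is $\frac\alpha\pi+\frac{2\alpha}\pi(1-\vartheta\cot\vartheta)-\frac\alpha\pi$.
\end{proof}

\section{Discussion}\label{disc}

We comment on three points:
\begin{itemize}
\item[(i)] the relation to the classical result;
\item[(ii)] the gauge-invariant field;
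\item[(iii)] what remains open.
\end{itemize}

In \cite{her21} the choice of gauge removes the logarithmic phase acquired along a straight trajectory. The same mechanism is visible in Lemma \ref{Psi}: the whole exponent comes from the self-interaction of the straight line. Recoil and spin affect only $M$ and the amplitude. Closed fermion loops enter the exponent only through the number $Z_3$, which is read off from the photon propagator. In the gauge $\xi=3Z_3$ the leading term of \eqref{Das} is annihilated by contraction with $x$, so a single gauge serves for all directions.

Covariant gauges do not provide a positive scalar product for charged states, which is the reason for including statement (D). For Dirac's field the exponent vanishes only in the rest direction of the Coulomb cloud. The substitution $\vartheta=i\chi$, with $\chi$ the rapidity, turns it into the Bloch--Nordsieck exponent $-\frac{2\alpha}\pi(\chi\coth\chi-1)$.

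We have not justified this continuation to real time. Nor do we treat functions with several electron lines, which are needed for scattering amplitudes. Finally, our $e_0$ tends to zero with $m$, so nothing is claimed about the continuum limit.

\appendix

\section{Linear response}\label{resp}

In Appendices \ref{resp}--\ref{cum} we take $\xi=1$. A change of $\xi$ affects only the independent Gaussian field $P_LA$, hence only the quadratic term in \eqref{cumexp}. Until limits are taken, $\Lambda$ is finite and $\sigma>0$. The symbol $\n B$ denotes all forward differences of all components of $B$, so that $\n^*\n=-\Delta$. Semicolons denote cumulants, $\la x\ra=1+|x|$, and $\ep=1/100$.

The terms of \eqref{Gamma} and the functions $W$ will be called \emph{local functions} of size $L$. Up to translations, and for all boxes together, there are at most $CL^8$ of them for each $L$. They satisfy $|f|_\eta\leq Ce^{-\eta L}$. Constant potentials are gradients. So in $f^{(k)}(A)[B_1,\dots,B_k]$ we may subtract a constant from any $B_i$, and thus express this argument by $\n B_i$, at the cost of a factor $CL$. In particular,
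\begin{equation}\label{hess}
 \Gamma''(A)=\n^*a(A)\n,\qquad|a(x,y)|\leq Ce^2e^{-c|x-y|}.
\end{equation}
The measure is even by \eqref{sym}. By \eqref{hess} and the Brascamp--Lieb \cite{bl76} and Cram\'er--Rao inequalities,
\begin{equation}\label{BL}
 (1-Ce^2)\Cc\leq\Dc\leq(1+Ce^2)\Cc,\qquad\la e^{A(j)}\ra\leq e^{(j,\Cc j)}.
\end{equation}

\begin{lem}\label{green}
Let $a(s)$ be measurable in $s\in\R$ and obey the bound in \eqref{hess}. Put $\rho(s,x)=1+|s|^{1/2}+|x|$. For small $e$ the retarded Green function $\Gc$ of $\partial_s-\Delta+\sigma^2+\n^*a(s)\n$ satisfies
\[
 |\n^i\Gc\n^{*j}(s,x;s',x')|\leq Ce^{-\sigma^2(s-s')}\rho(s-s',x-x')^{-4-i-j+\ep},\qquad i,j\in\{0,1\}.
\]
\end{lem}
\begin{proof}
The dependence on $\sigma$ is explicit, so let $\sigma=0$. The heat kernel $\Gc_0$ obeys these bounds with $\ep=0$. The operator $Y_0=\n\Gc_0\n^*$ is bounded on $L^r(\R\times\Z^4)$, $r=1000$, by the Marcinkiewicz multiplier theorem.

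Let $b=6-\ep$, so that $b<6/r'$, where $r'$ is the dual exponent. Then $Y_0$ is also bounded for the norm $\|\rho^bf\|_r$. Indeed, as in \cite{ste57}, the kernel $\rho(z-z')^{-6}|\rho(z)^b\rho(z')^{-b}-1|$ defines a bounded operator on $L^r$, by Schur's test with a power of $\rho$. In the same norm $a$ is of order $e^2$. The column $Y_0(\cdot\,;0)$ has finite norm, because $\ep r>6$.

Hence the column of $Y=\n\Gc\n^*=\sum_k(-Y_0a)^kY_0$ has bounded norm. We insert this into $Y=Y_0-Y_0aY$ and use H\"older's inequality with $\|\rho(z-\cdot)^{-6}\rho^{-b}\|_{r'}\leq C\rho(z)^{-b}$. This proves the case $i=j=1$, since the origin is arbitrary. The other cases follow by convolution of the bounds in
\begin{equation}\label{GY}
 \Gc=\Gc_0-\Gc_0\n^*(a-aYa)\n\Gc_0 .\qedhere
\end{equation}
\end{proof}

After integration over time the majorants become $\Kc_i(x)=\int_0^\infty e^{-\sigma^2s}\rho^{-4-i+\ep}ds$. They satisfy
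\begin{equation}\label{Kb}
 \Kc_i\leq C\la x\ra^{-2-i+\ep},\qquad
 \|\Kc_0\|_2+\|\Kc_2\|_1\leq C\sigma^{-\ep},\qquad
 \|\Kc_1\|_1+\|\,|x|\Kc_2\|_1\leq C\sigma^{-1-\ep}.
\end{equation}

Let $\Vc_i$ be finitely many real functions of finitely many $A_\beta$, with bounded derivatives of all positive orders. The measure tilted by $\exp\sum z_i\Vc_i$ is invariant for the Langevin equation
\[
 dA=-\Big[(-\Delta+\sigma^2)A+\Gamma'(A)-\sum_iz_i\Vc_i'(A)\Big]ds+\sqrt2\,d\mathsf w ,
\]
where $\mathsf w_\beta$ are independent Brownian motions. The nonlinear drift is bounded in $\ell^2$, with all derivatives. For small real $z$ the full drift is strictly monotone in $\ell^2$. Starting the equation in the remote past one therefore obtains stationary solutions $A^z$, all driven by the same noise (see e.g.\ \cite{dz96}). The difference $B=A^z-A^0$ and its $z$-derivatives are bounded in $\ell^2$, uniformly in time and noise.

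We write $A=A^0$ and take $a(s)=a(A(s))$ in Lemma \ref{green}. Then
\begin{equation}\label{Beq}
 \la f\ra_z=\mathbb Ef(A+B),\qquad
 B=\Gc\Big[\sum_iz_i\Vc_i'(A+B)-\Gamma'(A+B)+\Gamma'(A)+\Gamma''(A)B\Big].
\end{equation}
We use these equations only for the Taylor coefficients at $z=0$. By multilinearity they then hold for complex $\Vc_i$ as well. Absolute values of the coefficients of $B$ always include the supremum over the time $s$ and the noise.

\begin{proof}[Proof of Theorem \ref{photon}(i)]
Let $f$ be a smooth function of finitely many variables, with bounded derivatives. For $\Lambda\subset\Lambda'$ we interpolate linearly between $\Gamma_\Lambda$ and $\Gamma_{\Lambda'}$, which preserves \eqref{hess}. By \eqref{Beq} with $\Vc=f$, the derivative of $\la f\ra$ along the interpolation is bounded by
\[
 |\la f;\Gamma_{\Lambda'}-\Gamma_\Lambda\ra|\leq C_f\sum_y\Kc_1(y)e^{-c\,\mathrm{dist}(y,\Lambda^c)} .
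\]
This tends to zero as $\Lambda\uparrow\Z^4$. So the limit exists for all sequences of boxes, and it has the stated invariances. Next,
\begin{equation}\label{dsig}
 \partial_{\sigma^2}\la f\ra=-\frac12\sum_\beta\la f;A_\beta^2\ra=-\frac12\sum_\beta\la f;A_\beta;A_\beta\ra .
\end{equation}
For $\Vc_1=f$ and $\Vc_2=A_\beta$, the last cumulant is the mean value at $\beta$ of $B_{12}=\Gc(f''B_2-\Gamma'''[B_1,B_2])$, where subscripts denote $z$-derivatives. So \eqref{dsig} is bounded by $C_f(\|\Kc_0\|_2^2+\|\Kc_1\|_1\|\Kc_1\|_2^2)\leq C_f\sigma^{-1-\ep}$. This is integrable with respect to $\sigma^2$, so the limit $\sigma\downarrow0$ exists. Tightness, Gaussian tails and convergence of moments follow from \eqref{BL}.
\end{proof}

\section{Photon propagator}\label{phot}

\begin{proof}[Proof of Theorem \ref{photon}(ii)]
By \eqref{Beq}, $\Dc=\mathbb E\int\Gc\,ds'$. Hence $|\n\Dc(x)|\leq C\la x\ra^{-3+\ep}$. By \eqref{GY} and stationarity,
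\[
 \Dc=\Cc-\Cc\n^*R\n\Cc,\qquad|R(x,y)|\leq C\Kc_2(x-y).
\]
In infinite volume this holds with a translation invariant $R$: take a limit point and average it over translations. Define the matrix $\Sigma_\sigma(k)=\hat\Dc(k)^{-1}-|\hat k|^2-\sigma^2$. By \eqref{Kb}, $\hat R(k)=\hat R(0)+O(|k|\sigma^{-1-\ep})$ and $\hat R(0)=O(\sigma^{-\ep})$. So for small $\sigma$ there is a matrix-valued quadratic form $Q_\sigma$ such that
\begin{equation}\label{Qs}
 |\Sigma_\sigma(k)-Q_\sigma(k)|\leq C\sigma^{2-\ep}|k|^2\qquad\text{for }|k|\leq\sigma^3 .
\end{equation}

To compare different $\sigma$ we estimate the fourth cumulant. Take $\Vc_1=A(j_1)$, $\Vc_2=A(j_2)$ and $\Vc_3=A_\beta$. Then $\la\Vc_1;\Vc_2;A_\beta;A_\beta\ra=\mathbb EB_{123}(\beta)$, where
\begin{gather*}
 B_{ij}=-\Gc\,\Gamma'''[B_i,B_j],\\
 B_{123}=-\Gc\big(\Gamma^{(4)}[B_1,B_2,B_3]+\Gamma'''[B_1,B_{23}]+\Gamma'''[B_2,B_{13}]+\Gamma'''[B_3,B_{12}]\big).
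\end{gather*}
We put a gradient on every argument of every vertex. The cumulant is then majorized by trees with lines $\Kc_1$ and $\Kc_2$. So it is absolutely summable over three of its arguments, with a majorant independent of $\Lambda$.

For $i=1,2$ we have $\n B_i=(1-Ya)\n\Cc j_i$, so $\|\n B_i\|_\infty\leq C\sigma^{-\ep}\|\n\Cc j_i\|_\infty$. The two lines which end at $\beta$ are bounded in $\ell^2$, uniformly in $\sigma$. The inner line has $\ell^1$-norm at most $C\sigma^{-\ep}$. Thus
\[
 |\la A(j_1);A(j_2);A_\beta;A_\beta\ra|\leq C\sigma^{-3\ep}\|\n\Cc j_1\|_\infty\|\n\Cc j_2\|_\infty .
\]
We pass to infinite volume and let $j_1$ and $j_2$ tend to plane waves, using slowly varying cutoffs. Formula \eqref{dsig} for a product of two potentials then gives
\[
 \partial_{\sigma^2}\hat\Dc=-\hat\Dc^2+O\Big(\frac{\sigma^{-3\ep}|k|^2}{(|k|^2+\sigma^2)^2}\Big).
\]
By \eqref{BL} it follows that $|\partial_{\sigma^2}\Sigma_\sigma|\leq C\sigma^{-3\ep}|k|^2$. Hence $|\Sigma_\sigma(k)-\Sigma_0(k)|\leq C\sigma^{2-3\ep}|k|^2$.

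Together with \eqref{Qs} this shows that $Q_\sigma$ converges to a form $Q$, at the rate $\sigma^{2-3\ep}$. The choice $\sigma=|k|^{1/3}$ gives $\Sigma_0(k)=Q(k)+O(|k|^{5/2})$. By lattice symmetry,
\[
 Q_{ab}(k)=c_1|k|^2\delta_{ab}+c_2k_ak_b+c_3k_a^2\delta_{ab}.
\]
The field $P_LA$ is free, so $Q(k)k=0$. This forces $c_3=0$ and $c_2=-c_1$. We put $Z_3=(1+c_1)^{-1}$, which is $1+O(e^2)$ by \eqref{BL}. For $\sigma=0$ and any $\xi$ we obtain
\[
 \hat\Dc^\xi_{ab}(k)=\frac{Z_3\delta_{ab}}{|k|^2}+(\xi-Z_3)\frac{k_ak_b}{|k|^4}+O(|k|^{-3/2}).
\]

The main term is the continuum Fourier transform of the main term in \eqref{Das}. We smooth both kernels at a scale $r$, by a Schwartz function with compactly supported Fourier transform. The smoothed kernels differ by $O(r^{-5/2})$. By the gradient bound, for $r=|x|^{6/7}$ the smoothing changes each kernel at $x$ by $O(r|x|^{-3+\ep})$. Both errors are $O(|x|^{-15/7+\ep})$, and $15/7-\ep>17/8$.
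\end{proof}

\section{Higher cumulants}\label{cum}

\begin{proof}[Proof of Theorem \ref{photon}(iii)]
We define $c_\nu$ by the Taylor series
\[
 \log\Big\la\exp\sum_tz_t\Vc_t\Big\ra=-\frac{e^2}2\sum_{s,t}z_sz_t(j_s,\Dc j_t)+\sum_{\nu\neq0}c_\nu z^\nu .
\]
For a formal series $F=\sum_\nu F_\nu z^\nu$ of lattice fields we put
\[
 \|F\|_{r,b}=\sup_{t\in\Z}\sum_\nu K^{|\nu|}d(t,\nu)^b\sup_{\rm words}\|F_\nu(t,\cdot)\|_{\ell^r(\Z^3)},\qquad
 d(t,\nu)=\max_{t'\in\supp\nu}\la t-t'\ra .
\]
Here $t$ is the Euclidean time. We shall estimate
\[
 [B]=\|B\|_{\infty,0}+\|\n B\|_{2,0}+\|\n B\|_{\infty,3/2}.
\]

Equation \eqref{Beq} has the form $B=B^{\rm lin}+B'$, where
\[
 B^{\rm lin}=ie\sum_tz_t\Gc j_t,\qquad B'=\Gc\n^*N ,
\]
and $N$ collects the terms with $W_t$ and $\Gamma$. Each $j_t$ has $\ell^1$-norm at most $C_*$ and lives at the times $t-1$ and $t$. By \eqref{Kb}, the three sequences
\[
 \|\Kc_0(t,\cdot)\|_\infty,\qquad\|\Kc_1(t,\cdot)\|_2,\qquad\la t\ra^{3/2}\|\Kc_1(t,\cdot)\|_\infty
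\]
are $O(\la t\ra^{-3/2+\ep})$, so they are summable. Hence $[B^{\rm lin}]\leq C_*e$. Young's inequality on $\Z^3$, with $d(t,\nu)\leq\la t-t'\ra+d(t',\nu)$, gives
\begin{equation}\label{Bp}
 [B']\leq C\big(\|B'\|_{2,0}+\|B'\|_{\infty,3/2}\big)\leq C\big(\|N\|_{1,0}+\|N\|_{2,3/2}\big).
\end{equation}

Now we estimate $N$, assuming $[B]\leq1$. We majorize the derivatives of a local function by their sum over all local functions of the same size. This majorant does not depend on the word or on the position. Powers of $L$ are absorbed by $e^{-\eta L}$.

The part of $N$ which comes from $\Gamma$ is a sum of terms $f^{(k+1)}[\,\cdot\,,B,\dots,B]/k!$ with $k\geq2$. For the norm $\|\cdot\|_{1,0}$ we express two arguments by $\n B$ and bound them in $\|\cdot\|_{2,0}$. For the norm $\|\cdot\|_{2,3/2}$ we note that $d(t,\nu^1+\dots+\nu^k)=\max_id(t,\nu^i)$. We bound the gradient of an argument which realizes the maximum in $\|\cdot\|_{\infty,3/2}$, and the gradient of another argument in $\|\cdot\|_{2,0}$. In both cases all remaining arguments are bounded, bond by bond, by $\|B\|_{\infty,0}$, and they cost no powers of $L$. The sum over $k$ converges for $e\leq\eta/2$, by the definition of $|f|_\eta$. The total is at most $Ce^3[B]^2$.

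The other part consists of the terms $z_tW_t^{(k+1)}[\,\cdot\,,B,\dots,B]/k!$ with $k\geq0$. For each $t$ and each word they are supported in one cube of side $CL$, so there is no sum over space. The weight is either at most $CL^{3/2}$, or it is carried by the gradient of one argument. The norm $\|\cdot\|_{1,3/2}$ of this part is at most $C_*e$. Altogether
\[
 [B]\leq C_*e+Ce^3[B]^2 .
\]
The terms of $N$ of a given degree in $z$ involve only terms of $B$ of lower degree. By induction on the degree, $[B]$ and all expressions in \eqref{Bp} are at most $C_*e$.

The derivative of the logarithm with respect to $z_t$ is
\[
 \mathbb E\,\Vc_t(A+B)=ie\,\mathbb EB^{\rm lin}(j_t)+ie\,\mathbb EB'(j_t)+\la W_t\ra+\mathbb E\big[W_t(A+B)-W_t(A)\big].
\]
The first term is the derivative of the quadratic part. The coefficients of the other three are summable with the weight $K^{|\nu|}d(t,\nu)^{3/2}$, with sum at most $C_*e$. For the second term this is \eqref{Bp}. For the third we use $W_t(0)=0$ and $\la|A_\beta|\ra\leq C$. The fourth is estimated as the $W$-part of $N$. This proves \eqref{cumb}, uniformly in $\Lambda$ and $\sigma$.

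Each cumulant converges when the cutoffs $\Lambda$ and $\sigma$ are removed, so \eqref{cumb} holds in the limit. The function $\la\exp\sum z_t\Vc_t\ra$ is entire, and the series for its logarithm converges absolutely for $|z_t|\leq1$. This gives \eqref{cumexp}.

Finally, we add the Coulomb currents. Since $|j_0(\y)|\leq C\la\y\ra^{-2}$ on one slice, we have $|\Gc j_0(y)|\leq C\la y\ra^{-1+\ep}$ and $|\n\Gc j_0(y)|\leq C\la y\ra^{-2+\ep}$. So the bound on $[B^{\rm lin}]$ remains true. For the term $B'(j_0)$ we use $\|j_0\|_{5/3}\leq C$ and
\[
 \|B'\|_{5/2,\,3/10}\leq\|B'\|_{2,0}^{4/5}\,\|B'\|_{\infty,3/2}^{1/5}\leq C_*e .
\]
The same holds for $j_{n+1}$. Thus \eqref{cumb} holds for $t=1,\dots,n$. For the remaining multi-indices, those supported in $\{0,n+1\}$, we obtain it with the exponent $3/10$ in place of $3/2$. It is in this sense that the last assertion of (iii) is meant for them; since $3/10>1/8$, this suffices for \eqref{edge}. When the cutoff on $h$ is removed, $B^{\rm lin}$ converges in the norm $[\,\cdot\,]$ and the currents converge in $\ell^{5/3}$. Hence each $c_\nu$ converges.
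\end{proof}

\section{A renewal lemma}\label{ren}

\begin{proof}[Proof of Lemma \ref{renewal}]
Put $\tau=\sum_{r,\x}r\pi_r=1+O(\vep_0)$. Add to $\pi^0$ a combination of second differences of $\delta_0$, with coefficients $O(\vep_0)$, so that the resulting one-step kernel $h$ satisfies
\[
 \tau\sum_\x u\otimes u\,h=\sum_{r,\x}u\otimes u\,\pi_r .
\]
Let $\hat h(\qv)=\sum_\x e^{i\qv\cdot u}h$ and $\Theta=\sum_\x u\otimes u\,h$. By \eqref{pi0} and Lemma \ref{local}, $\log\hat h=-\frac12\qv\cdot\Theta\qv+O(|\qv|^3)$ near zero. For $\qv=\qv'+i\qv''$, with $\qv'\in[-\pi,\pi]^3$ and small $\qv''$,
\[
 |\hat h(\qv)|\leq\exp(-c|\qv'|^2+C|\qv''|^2).
\]
Fourier inversion along $|\qv''|=5\theta/(4\sqrt l)$ shows that $H_l=h^{*l}$ satisfies $\|H_l\|_{l,\theta}\leq C$. Inversion along real $\qv$ gives the Gaussian local limit for $H_l$, with covariance $\Theta$.

Put $\varrho_0=(1-\tau)\delta_0$ and $\varrho_r=\tau h\delta_{r1}-\pi_r$ for $r\geq1$. With convolution in space and time, $(1-\pi)*H=\tau+E$, where $E_l=\sum_{r\leq l}\varrho_r*H_{l-r}$. The moments of $\varrho$ with $1$, $u$, $r$ and $u\otimes u$ vanish. So the sum of $\varrho$ against the polynomial
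\[
 \mathcal P=1+i\qv\cdot u-\tfrac12(\qv\cdot u)^2+\tfrac12r\,\qv\cdot\Theta\qv
\]
is zero, and
\[
 \hat E_l(\qv)=\sum_{r\geq1}\sum_\x\varrho_r\big(1_{r\leq l}\,e^{i\qv\cdot u}\hat h^{l-r}-\hat h^l\mathcal P\big),\qquad l\geq1 .
\]

Let $|\qv''|\leq5\theta/(4\sqrt l)$. For $r\leq l/2$ we have $|\qv''|\leq0.9\,\theta/\sqrt r$, and
\[
 |e^{i\qv\cdot u}\hat h^{l-r}-\hat h^l\mathcal P|\leq C(r/l)^{3/2}e^{\theta|u|/\sqrt r}e^{-cl|\qv'|^2}.
\]
This follows from Taylor's formula if $|\qv|\sqrt r$ is small, and by estimating each term separately otherwise. For $r>l/2$ we have $|\hat h^l\mathcal P|\leq C(r/l)e^{\theta|u|/\sqrt r}e^{-cl|\qv'|^2}$. The terms $\varrho_r*H_{l-r}$ with $l/2<r\leq l$ are estimated directly by the convolution inequality. Fourier inversion gives
\[
 \|E_l\|_{l,\theta}\leq C\sum_{r\geq1}\|\varrho_r\|_{r,\theta}\min\{(r/l)^{3/2},\,r/l\}.
\]
Therefore $\sum_ll^\delta\|E_l\|_{l,\theta}\leq C\sum_rr^{1+\delta}\|\varrho_r\|_{r,\theta}\leq C\vep_0$.

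The part of $\tau+E$ at time zero is $\delta_0$. So for small $\vep_0$ the Neumann series for $X=(\tau+E)^{-1}$ converges, and $\sum_{l\geq1}l^\delta\|X_l\|_{l,\theta}\leq C\vep_0$. Since $\omega=H*X$, the bound on $\omega_l$ follows. In $\omega_l=\sum_rH_{l-r}*X_r$ the terms with $r>\sqrt l$ have total norm $O(l^{-\delta/2})$. In the other terms we insert the local limit of $H$. This gives the local limit of $\omega$, with the additional factor $\sum_{r,\x}X_r=1+O(\vep_0)$.
\end{proof}

\end{document}
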